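# FJRW virtual classes of Fermat polynomials via Hermitian forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $q=r-1$ is a power of a prime $p$, as it is for the cubic, the quartic and the quintic. We prove a formula, valid in every genus, for the narrow FJRW virtual class of the LG pair $(x_1^r+\cdots+x_m^r,\mu_r)$. It involves the virtual classes in fewer variables, Hall–Littlewood polynomials in Chiodo's classes, and one Brill–Noether cycle. This cycle lives in characteristic $p$, where the Fermat polynomial is a Hermitian form, and its multiplicity is the order of the unitary group $U_m(q)$. As a consequence, over $\mathbb C$, Witten's class in genus $g$ satisfies an explicit monic equation of degree $g+1$ with tautological coefficients.

## 1. Introduction

Fix $r\ge3$ and narrow monodromies $\gamma=(k_1,\dots,k_n)$, with $1\le k_i\le r-1$. Let $M=\overline{\mathcal M}^{1/r}_{g,\gamma}$ be the moduli stack of stable $r$-spin curves, assumed nonempty. Let $\pi:\mathcal C\to M$ be the universal curve and $\mathcal L$ the universal $r$-th root of $\omega^{\log}$. Cosection localization [KL, CLL] gives *Witten's top Chern class*
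$$c_W\in A^D(M),\qquad D=-\operatorname{rank}R\pi_*\mathcal L=\frac{(r-2)(g-1)+\sum_i(k_i-1)}{r}.$$
We use the sign convention of [CLL], so that $c_W=c_D(R^1\pi_*\mathcal L)$ in the concave case. By the product formula [CLL, Theorem 4.11], the virtual class of the Landau–Ginzburg (LG) pair
$$(x_1^r+\cdots+x_m^r,\ \mu_r)$$
is the power $c_W^m$, taken on $M$. Up to normalization, its integrals are the narrow FJRW invariants [FJR] of this pair.

The push-forward of $c_W$ to $\overline{\mathcal M}_{g,n}$ is well understood, but it does not record how $c_W$ intersects itself on $M$. For $r=3$, $g=1$ and $\gamma=(2,2,2)$, Li, Li, Shen and Zhou [LLSZ] started from the formula
$$c_W=-c_1(R\pi_*\mathcal L)-3[\mathcal D],\tag{1.1}$$
where $\mathcal D$ is the locus on which $\mathcal L$ has a section. They expanded its cube and found $\int c_W^3=1/108$. This number is the initial value for the LG/CY correspondence of the cubic [LSZ].

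For the quintic, the integrals of $c_W^5$ play the same role [CLLL]. The all-genus LG/CY correspondence ([GJR], see also [CCF]) and the conifold gap [CGYZ] have recently been established. They leave finitely many numbers undetermined in each genus. The classical boundary conditions fix these through genus 53. See [He] for recent computations beyond that range, and [MP] for an algorithm by degeneration.

**Main result.** We extend (1.1) to all genera and all powers of $c_W$. Assume from now on that
$$r=q+1,\qquad q\text{ a power of a prime }p,\qquad t=-q .$$
This includes $r=3,4,5,6,8,9,10$.

Write $c_j=c_j(-R\pi_*\mathcal L)$, with $c_j=0$ for $j<0$. These classes are tautological and are computed by Chiodo's formula [Chi]. For $\lambda=(\lambda_1,\dots,\lambda_m)$, define the Hall–Littlewood class [Mac, III.2]
$$Q_\lambda=\prod_{i<j}\frac{1-R_{ij}}{1-tR_{ij}}\;c_{\lambda_1}\cdots c_{\lambda_m}.\tag{1.2}$$
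Here $R_{ij}$ raises the $i$-th index by one and lowers the $j$-th by one. The rectangle with $i$ parts equal to $D$ is denoted by $(D^i)$, and $Q_{(D^0)}=1$. Put
$$(t)_m=\prod_{i=1}^m(1-t^i),\qquad \binom mi_t=\frac{(t)_m}{(t)_i\,(t)_{m-i}} .$$

Over $\kappa=\overline{\mathbb F}_p$, the Fermat polynomial $\sum x_i^q\,x_i$ is a Hermitian form. Its group of linear symmetries is the finite unitary group $U_m(q)$, of order
$$|U_m(q)|=q^{\binom m2}\prod_{i=1}^m\big(q^i-(-1)^i\big)=t^{\binom m2}(t)_m .$$
The stack $M$ is smooth and proper over $\mathbb Z[1/r]$ by [AJ]. For a prime $\ell\neq p$, we therefore identify the $\ell$-adic cohomology rings of $M_{\mathbb C}$ and $M_\kappa$. Consider the Brill–Noether stack
$$G_m=\{(C,L,S)\ :\ (C,L)\in M_\kappa,\ \ S\subset H^0(C,L),\ \ \dim S=m\}.$$

**Theorem 1.1.** *For all $g$, all narrow $\gamma$ and all $m\ge1$, the stack $G_m$ carries a virtual class of dimension $3g-3+n-mD$. Its push-forward $Z_m$ to $M_\kappa$ satisfies*
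$$\sum_{i=0}^m(-1)^i\,t^{\binom i2}\binom mi_t\;Q_{(D^i)}\;c_W^{\,m-i}=(-1)^m\,|U_m(q)|\;Z_m\tag{1.3}$$
*in $H^{2mD}(M,\mathbb Q_\ell)$.*

For $m=1$, this reads $c_W=c_D-rZ_1$, so the coefficient $3$ in (1.1) is $|U_1(2)|$. The case $m=1$ is essentially known in characteristic zero (compare [CJRS]). The new content is for $m\ge2$.

The usual expected codimension of $G_m$ is $m(m+D)$. The Frobenius morphism provides $m^2$ independent cosections, which lower it to $mD$. A spin structure has at most $g$ independent sections, so we obtain a statement over $\mathbb C$.

**Corollary 1.2.** *For $m>g$, the left side of (1.3) vanishes in $H^*(M_{\mathbb C},\mathbb Q)$. Hence, for every $N$,*
$$c_W^N=\sum_{j=0}^{g}T_{N,j}\;c_W^{\,j},$$
*where the $T_{N,j}$ are explicit polynomials in Chiodo's classes.*

Thus the genus $g$ virtual classes in any number of variables are determined by those in at most $g$ variables. The relation for $m=g+1$ has degree $(g+1)D$. This is at most $\dim M$ whenever $r>g+1$ and there are sufficiently many markings with $k_i=2$.

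The proof also gives a dimension bound. It is an analogue of Harris's bound for theta characteristics [Har]. For smooth curves in characteristic zero, the case $m=1$ was treated by Polishchuk [Pol].

**Corollary 1.3.** *Every irreducible component of the locus $\{h^0(L)=m\}\subset M_\kappa$ has codimension at most $mD$.*

These results fall short of determining the quintic invariants in all genera, because we do not evaluate $\deg Z_5$ for $g\geq5$. The numerical invariants in lower genus were already accessible. What is new is the identity of classes on the spin moduli stack. We do not know whether Corollary 1.2 holds when $r-1$ is not a prime power.

Several ingredients come from elsewhere. Forms that are Frobenius-linear in one variable are studied by Cheng [Che] under the name $q$-bic forms. Our classifying stack resembles the stacks of zips, whose Chow rings are computed in [Bro]. Testing an identity on strata is the method of Atiyah–Bott [AB] and Rimányi [Rim]. Formula (1.3) is a relative of Pragacz's $Q$-polynomial formulae for symmetric degeneracy loci [Pra]. The nested contour integrals in the appendix are of the kind used in [BC].

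**Plan of the paper.** Section 2 proves a degeneracy locus formula for complexes with a Frobenius-twisted pairing. Section 3 reduces Witten's class modulo $p$ and proves the results above. Section 4 treats the quintic and the genus-one cubic. Appendix A contains a residue computation.

## 2. Brill–Noether cycles via Hermitian complexes

Chow groups have rational coefficients. All stacks in this section are quotient stacks of finite type over $\kappa$, and we use the intersection theory of [EG]. The pull-back of a bundle or a homomorphism by the absolute $q$-Frobenius is denoted by $(\cdot)^{[q]}$. It multiplies Chern roots by $q$.

### 2.1. Definition and basic properties

**Definition 2.1.** A *Hermitian complex* of index $D\geq0$ on a stack $X$ consists of a map $d:A\to B$ of vector bundles, of ranks $a$ and $b=a+D$, together with pairings
$$\sigma:A^{[q]}\otimes B\to\mathcal O,\qquad \tau:B^{[q]}\otimes A\to\mathcal O .$$
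We require:

- **(H1)** $\sigma\circ(1\otimes d)+\tau\circ(d^{[q]}\otimes1)=0$ on $A^{[q]}\otimes A$.
- **(H2)** The map $(d^{[q]},\sigma):A^{[q]}\to B^{[q]}\oplus B^\vee$ is injective on every fibre.

No symmetry between $\sigma$ and $\tau$ is imposed. We put $c_j=c_j(B-A)$ and define $Q_\lambda$ by (1.2).

Let $\rho:\mathrm{Gr}(m,A)\to X$ be the Grassmann bundle, with tautological subbundle $S$. Let $\iota:G_m\hookrightarrow \mathrm{Gr}(m,A)$ be the zero scheme of the section $s=d|_S$ of $\mathrm{Hom}(S,B)$. By (H2), $\sigma$ induces a surjection $B\to(S^{[q]})^\vee$ on $G_m$. Denote its kernel by $B_S$.

**Lemma 2.2.** *The normal cone of $\iota$ is contained in the subbundle $\mathrm{Hom}(S,B_S)$ of $\mathrm{Hom}(S,B)|_{G_m}$.*

*Proof.* Let $I$ be the ideal of $G_m$. For local sections $x$ of $S^{[q]}$ and $y$ of $S$, condition (H1) gives
$$\sigma(x,sy)=-\tau(s^{[q]}x,y)\in I^q\subset I^2 .$$
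So the linear equations defining $\mathrm{Hom}(S,B_S)$ map to zero in $I/I^2$. ∎

An embedding of the normal cone in a vector bundle defines a bivariant class $\iota^!$, by specialization to the cone followed by intersection with the zero section [Man]. Here $\iota^!$ has degree $m(b-m)$. For smooth $X$, we set $[G_m]^{\rm vir}=\iota^![\mathrm{Gr}(m,A)]$, which has dimension $\dim X-mD$.

For a symmetric polynomial $f$ in the Chern roots of $S^\vee$, define an operational class on $X$ by
$$Z_m[f]\cap\alpha=(\rho\iota)_*\big(f\cap\iota^!\rho^*\alpha\big).$$
Its formation commutes with base change. Put $Z_m=Z_m[1]\in A^{mD}(X)$, so that $Z_0=1$ and $Z_m=0$ for $m>a$. Finally, put
$$w=c_D-(q+1)Z_1 .\tag{2.1}$$

**Theorem 2.3.** *For every Hermitian complex and every $m\geq1$,*
$$\sum_{i=0}^m(-1)^i\,t^{\binom i2}\binom mi_t\,Q_{(D^i)}\,w^{m-i}=(-1)^m\,|U_m(q)|\,Z_m\quad\text{in }A^{mD}(X).$$

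The rest of this section is the proof.

### 2.2. The classifying stack

Fix vector spaces $A$ and $B$ of dimensions $a$ and $b$. Let $U$ be the scheme of triples $(d,\sigma,\tau)$ satisfying (H1) and (H2). A Hermitian complex of these ranks on $X$ is the same as a morphism
$$X\to\mathcal B=[U/(\mathrm{GL}_a\times \mathrm{GL}_b)].$$
Let $O_k\subset\mathrm{Hom}(A,B)$ be the orbit of maps with $k$-dimensional kernel. Let $U_k\subset U$ be its scheme-theoretic preimage, and let $\mathcal B_k\subset\mathcal B$ be the corresponding substack.

On $\mathcal B_k$ we have bundles $K=\ker d$ and $H=\operatorname{coker}d$, of ranks $k$ and $k+D$. By (H1) and (H2), $\sigma$ induces a surjection $H\to (K^{[q]})^\vee$. This gives an exact sequence
$$0\to H'\to H\to (K^{[q]})^\vee\to0,\qquad \operatorname{rank}H'=D .\tag{2.2}$$

**Proposition 2.4.**

1. *The stack $\mathcal B$ is smooth.*
2. *The stratum $\mathcal B_k$ is smooth of codimension $kD$, with normal bundle $\mathrm{Hom}(K,H')$.*
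3. *The ring $A^*(\mathcal B_k)$ is the polynomial ring on the Chern classes of $K$, $A/K$ and $H'$.*
4. *The restriction map $A^*(\mathcal B)\to\prod_{k=0}^aA^*(\mathcal B_k)$ is injective.*

*Proof.* (1) Condition (H2) is open. We show that the left side of (H1), viewed as a map to $(A^{[q]}\otimes A)^\vee$, has surjective differential. The differential of $d\mapsto d^{[q]}$ is zero, so the differential in question is
$$(\dot d,\dot\sigma,\dot\tau)\longmapsto \sigma(x,\dot dy)+\dot\sigma(x,dy)+\dot\tau(d^{[q]}x,y).\tag{2.3}$$
The last term produces every form vanishing on $K^{[q]}\otimes A$. By (H2), the first term can have any prescribed restriction to $K^{[q]}\otimes A$. Hence $U$ is smooth, cut out by $a^2$ independent equations.

(2) For fixed $d\in O_k$, the left side of (H1) is linear in $(\sigma,\tau)$. Its image consists of the forms vanishing on $K^{[q]}\otimes K$, so it has constant rank $a^2-k^2$. Thus $U_k$ is open in a vector bundle over $O_k$, and is smooth. Since $O_k$ has codimension $k(k+D)$, the codimension of $U_k$ in $U$ is $k(k+D)-k^2=kD$.

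The normal space of $U_k$ in $U$ injects into the normal space $\mathrm{Hom}(K,H)$ of $O_k$. Restricting (2.3) to $K^{[q]}\otimes K$ shows that its image lies in $\mathrm{Hom}(K,H')$. The dimensions agree, so the image is $\mathrm{Hom}(K,H')$.

(3) Let $\mathcal B'_k$ classify a map $d$ with kernel of constant rank $k$, together with a surjection $H\to(K^{[q]})^\vee$. Every such surjection comes from a solution of (H1): take $\tau=0$ and let $\sigma$ factor through $A^{[q]}\otimes H$. So $\mathcal B_k\to\mathcal B_k'$ is an affine bundle.

Now choose splittings of $K\subset A$, of $\operatorname{im}d\subset B$, and of (2.2). These choices form an affine bundle over $\mathcal B'_k$. Its total space is $B\mathrm{GL}_k\times B\mathrm{GL}_{a-k}\times B\mathrm{GL}_D$. The claim follows from homotopy invariance.

(4) Let $\alpha$ vanish on all strata. We show by induction on $k$ that it vanishes on the open substack $\mathcal B_{\le k}$. If it vanishes on $\mathcal B_{\le k-1}$, then on $\mathcal B_{\le k}$ it is the push-forward of some $\beta\in A^*(\mathcal B_k)$. Restriction to $\mathcal B_k$ gives
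$$c_{kD}\big(\mathrm{Hom}(K,H')\big)\cdot\beta=0 .$$
The first factor is a nonzero element of a polynomial ring, so $\beta=0$. ∎

### 2.3. Restriction to the strata

Let $\eta_1,\dots,\eta_k$ be the Chern roots of $K^\vee$, and let $y_1,\dots,y_D$ be those of $H'$. Put
$$h(u)=\prod_{j=1}^D(u+y_j),\qquad \varphi(u)=h(u)\prod_{i=1}^k\frac{u-t\eta_i}{u-\eta_i}.\tag{2.4}$$

**Lemma 2.5.** *On $\mathcal B_k$, the expansion of $\varphi$ at infinity is $\sum_j c_ju^{D-j}$, and*
$$Z_m=z_m(\eta):=\sum_{\substack{I\subset\{1,\dots,k\}\\|I|=m}}\ \prod_{i\in I}h(\eta_i)\prod_{i\in I,\ j\notin I}\frac{\eta_i-t\eta_j}{\eta_i-\eta_j}.\tag{2.5}$$

*Proof.* By (2.2), we have $B-A=H'+(K^{[q]})^\vee-K$ in K-theory. The Chern roots of $(K^{[q]})^\vee$ are $q\eta_i=-t\eta_i$. This gives the first claim.

Over $\mathcal B_k$ we have $G_m=\mathrm{Gr}(m,K)$. Its normal bundle in $\mathrm{Gr}(m,A)$ is $\mathrm{Hom}(S,\operatorname{im}d)$. So $[G_m]^{\rm vir}$ is the Euler class of
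$$\mathrm{Hom}(S,B_S/\operatorname{im}d)=\mathrm{Hom}\big(S,\ \ker(H\to(S^{[q]})^\vee)\big).$$
Apply the localization formula for the Grassmann bundle. At the subspace indexed by $I$, this bundle has roots $\eta_i+y_j$ for $i\in I$ and $1\le j\le D$, and $\eta_i+q\eta_j$ for $i\in I$ and $j\notin I$. The tangent roots are $\eta_i-\eta_j$ for $i\in I$ and $j\notin I$. This gives (2.5). ∎

*Proof of Theorem 2.3.* All the classes involved are pulled back from $\mathcal B$. By Proposition 2.4(4), it suffices to prove the identity on each $\mathcal B_k$. Lemma 2.5 and the case $m=1$ of Lemma A.1 give $c_D=t^kh(0)+(1-t)Z_1$. That is,
$$w|_{\mathcal B_k}=t^kh(0)=(-q)^k\,c_D(H').\tag{2.6}$$
The required identity is now Lemma A.2. ∎

**Remark 2.6.** For $D\geq1$, no nonzero polynomial in $w,c_1,c_2,\dots$ vanishes for all Hermitian complexes of index $D$. Indeed, on $\mathcal B_k$ we have
$$j!\operatorname{ch}_j(B-A)=\sum_i y_i^j+\big(q^j-(-1)^j\big)\sum_i\eta_i^j .$$
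These classes for $1\le j\le k$, together with (2.6), are algebraically independent, and $k$ is arbitrary. So any further evaluation of $Z_m$ must use more of the geometry of curves.

## 3. Witten's top Chern class via reduction modulo $p$

### 3.1. A reduced cycle in mixed characteristic

Let $R$ be the strict henselization of $\mathbb Z_{(p)}$, and embed it in $\mathbb C$. We regard $M$ as a smooth proper stack over $R$. The universal twisted curve is tame, because $p\nmid r$.

Let $\Sigma\subset\mathcal C$ be the union of the markings, and put $\mathcal L'=\mathcal L(-\Sigma)$. Since $\gamma$ is narrow,
$$E:=R\pi_*\mathcal L=R\pi_*\mathcal L' .$$
The spin structure gives a map $\mathcal L'^{\otimes r}\to\omega_\pi$, which is an isomorphism away from $\Sigma$. Denote the trace map by $\operatorname{tr}:R^1\pi_*\omega_\pi\to\mathcal O$. Fix a resolution $E\simeq[A\xrightarrow{d}B]$ by vector bundles on $M$.

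Let $P\subset\mathbb P(A)$ be the zero scheme of the section of $B(1)$ induced by $d$. It carries a tautological section $x$ of $\mathcal L'(1)$. The cosection
$$\beta:B(1)|_P\to\mathcal O_P(r),\qquad \xi\mapsto\operatorname{tr}(x^q\,\xi),$$
is surjective by Serre duality, since the curves are reduced.

**Lemma 3.1.** *Over $R$, the normal cone of $P$ in $\mathbb P(A)$ lies in $\ker\beta$.*

*Proof.* Work over an affine chart of $\mathbb P(A)$ on which $\mathcal O(1)$ is trivial, and let $I$ be the ideal of $P$. Consider the obstruction to extending $x$ to the first infinitesimal neighbourhood of $P$. It is the class
$$o(x)\in H^1(\mathcal L'\otimes I/I^2)$$
of the defining section of $P$, viewed in $B\otimes I/I^2$.

If $x_\alpha$ are local lifts of $x$, then the $x_\alpha^r$ are local lifts of $x^r\in H^0(\omega_\pi)$, and
$$x_\alpha^r-x_{\alpha'}^r=r\,x^q(x_\alpha-x_{\alpha'}).$$
So $r\,x^q\,o(x)$ is the obstruction to extending $x^r$. This obstruction vanishes, because $\pi_*\omega_\pi$ is locally free and commutes with base change. As $r$ is invertible, $\operatorname{tr}(x^q\,o(x))=0$ in $I/I^2$. This says that $\beta$ vanishes on the normal cone. ∎

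Intersect the cone with the zero section of $\ker\beta$ and push forward. We obtain a class $z$ of codimension $D$ on $M$. The construction is bivariant, so it commutes with restriction to the two fibres over $R$ [Ful, Chapter 20]. The resulting classes $z_{\mathbb C}$ and $z_\kappa$ therefore have the same image in $\ell$-adic cohomology.

**Lemma 3.2.** *On $M_{\mathbb C}$ we have $c_W=c_D-r\,z_{\mathbb C}$.*

*Proof.* The moduli stack of spin curves with a field is the zero scheme $Y$ of $d$ in the total space of $A$. The class $c_W$ is obtained from the normal cone of $Y$, using the cosection $\xi\mapsto r\operatorname{tr}(x^q\xi)$. This cosection degenerates exactly along the zero section [CLL, §3].

Compactify $A$ to $V=\mathbb P(A\oplus\mathcal O)$. Let $\overline Y$ be the zero scheme of the section of $B(1)$ induced by $d$. The cosection extends to $B(1)|_{\overline Y}\to\mathcal O(r)$. Write the cycle of the normal cone of $\overline Y$ as $\mathfrak c_0+\mathfrak c_1$, where $\mathfrak c_0$ consists of the components lying over the zero section.

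Blow up the zero section of $V$. Let $\Delta_0$ be the exceptional divisor and $\Delta_\infty$ the divisor at infinity. On the strict transform of $\overline Y$, the cosection surjects onto $\mathcal O(r\Delta_\infty-q\Delta_0)$. Its kernel $N$ contains the strict transform $\tilde{\mathfrak c}_1$. Put $\alpha=0^!_N\,\tilde{\mathfrak c}_1$.

Omitting push-forwards to $M$, the definition of the localized Gysin map [KL, §2] gives
$$c_W=0^!_B\,\mathfrak c_0-q\,\Delta_0\cdot\alpha .$$
The Euler class of $B(1)$ on $V$ pushes forward to $c_D$. Computing it from the same cone, we get
$$c_D=0^!_B\,\mathfrak c_0+(r\Delta_\infty-q\Delta_0)\cdot\alpha .$$
The complement of the zero section in $V$ is a line bundle over $\Delta_\infty=\mathbb P(A)$. On this complement, the section and the cosection are pulled back from $\mathbb P(A)$. Hence $\Delta_\infty\cdot\alpha$ pushes forward to $z_{\mathbb C}$. Subtracting the two formulae proves the lemma. ∎

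### 3.2. The Hermitian structure

We now work over $\kappa$. The $q$-th power map $\mathcal L'\to\mathcal L'^{\otimes q}$ is additive, so it induces a morphism $E^{[q]}\to R\pi_*(\mathcal L'^{\otimes q})$. Cup product and trace then give
$$\theta:E^{[q]}\otimes E\longrightarrow\mathcal O[-1].$$

**Lemma 3.3.** *There is an affine bundle $M'\to M_\kappa$ on which $\theta$ is represented by pairings $(\sigma,\tau)$ that make $[A\to B]$ a Hermitian complex of index $D$.*

*Proof.* The morphism $\theta$ is a class in $\mathbb H^0(M_\kappa,\mathcal K)$, where $\mathcal K$ is the complex
$$(B^{[q]}\otimes B)^\vee\to(A^{[q]}\otimes B)^\vee\oplus(B^{[q]}\otimes A)^\vee\to(A^{[q]}\otimes A)^\vee$$
in degrees $-1,0,1$. The projection $\mathcal K\to\mathcal K^{-1}[1]$ sends $\theta$ to a class in $H^1(M_\kappa,\mathcal K^{-1})$. Let $M'$ be the corresponding torsor under the vector bundle $\mathcal K^{-1}$. On $M'$ this class vanishes, so $\theta$ is represented by a global cocycle $(\sigma,\tau)$ in $\mathcal K^0$. The cocycle condition is (H1).

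At a geometric point $(C,L)$, condition (H2) asks that
$$H^0(L')^{[q]}\to H^0(L'^{\otimes q})\hookrightarrow H^0(\omega_C\otimes L'^{-1})=H^1(L')^\vee$$
be injective. Let $x_i$ be a basis of $H^0(L')$. Then
$$\sum_i a_ix_i^q=\Big(\sum_i a_i^{1/q}x_i\Big)^q .$$
Since $C$ is reduced, this vanishes only if all $a_i=0$. ∎

The stack $G_m$ of the introduction is the zero scheme of $d|_S$ in $\mathrm{Gr}(m,A)$. On it, the surjection $B\to(S^{[q]})^\vee$ is given by $(x,\xi)\mapsto\operatorname{tr}(x^q\xi)$, so it is already defined over $M_\kappa$. The inclusion of cones in Lemma 2.2 can be checked on $M'$. Hence $[G_m]^{\rm vir}$ and $Z_m$ are defined over $M_\kappa$. The relative obstruction space at $(C,L,S)$ is
$$\mathrm{Hom}\big(S,\ \{\xi\in H^1(C,L):\operatorname{tr}(x^q\xi)=0\text{ for all }x\in S\}\big).$$

**Lemma 3.4.** *Every geometric point $(C,L)$ of $M$ satisfies $h^0(C,L)\le g$.*

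*Proof.* The map $x\mapsto x^r$ from $H^0(L')$ to $H^0(\omega_C)$ is given by $g$ homogeneous polynomials. They have no common zero other than the origin. ∎

### 3.3. A proof of Theorem 1.1

Apply Theorem 2.3 to the complex of Lemma 3.3. Pull-back along the affine bundle $M'\to M_\kappa$ is an isomorphism on Chow groups. So (1.3) holds in $A^*(M_\kappa)$, with $w$ in place of $c_W$.

For $m=1$, the constructions of §2.1 and §3.1 coincide, so $Z_1=z_\kappa$. By (2.1) and Lemma 3.2, the classes $w$ and $c_W$ have the same image in cohomology. The comparison isomorphism respects products and Chern classes, so (1.3) follows. ∎

*Proof of Corollary 1.2.* For $m>g$, the stack $G_m$ is empty by Lemma 3.4. The left side of (1.3) is a rational class that vanishes with $\mathbb Q_\ell$ coefficients, so it vanishes. For $m=g+1$, it is the value at $v=c_W$ of a monic polynomial in $v$ of degree $g+1$. Take $\sum_jT_{N,j}v^j$ to be the remainder of $v^N$ on division by this polynomial. ∎

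*Proof of Corollary 1.3.* The preimage of $\{h^0=m\}$ in $M'$ is the preimage of $\mathcal B_m$. By Proposition 2.4, $\mathcal B_m$ is locally cut out in $\mathcal B$ by $mD$ equations. ∎

## 4. Explicit computations

### 4.1. The Fermat quintic

Take $r=m=5$, so that $p=2$ and $t=-4$. In every genus, the virtual class of the Fermat quintic is
$$\begin{aligned}c_W^5={}&205\,c_D\,c_W^4+13940\,Q_{(D^2)}\,c_W^3-223040\,Q_{(D^3)}\,c_W^2\\&-839680\,Q_{(D^4)}\,c_W+2^{20}\,Q_{(D^5)}-|U_5(4)|\,Z_5 .\end{aligned}$$
For the primitive invariants, $\gamma=(2,\dots,2)$ and $5D=3g-3+n$. Then $Z_5$ is a zero-cycle. Its degree is a virtual count, in characteristic two, of stable five-spin curves with a five-dimensional space of sections. It vanishes for $g\le4$.

### 4.2. The genus-one invariant of the Fermat cubic

Take $r=3$, $g=1$ and $\gamma=(2,2,2)$. Then $t=-2$, $D=1$ and $Q_{(1,1)}=c_1^2-3c_2$. Corollary 1.2 with $m=2$ gives
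$$c_W^2+c_1c_W-2c_1^2+6c_2=0 .$$
Hence
$$c_W^3=(3c_1^2-6c_2)\,c_W-2c_1^3+6c_1c_2 .$$
Substituting (1.1), we obtain
$$c_W^3=c_1^3+18\operatorname{ch}_2(R\pi_*\mathcal L)\cdot[\mathcal D].$$

A curve in $\mathcal D$ consists of a genus-one tail, joined at a narrow node to a genus-zero curve carrying the three markings. So on $\mathcal D$, the complex $R\pi_*\mathcal L$ is a sum of two complexes, each pulled back from a one-dimensional moduli stack. Its second Chern character vanishes, and
$$\int_Mc_W^3=-\int_Mc_1(R\pi_*\mathcal L)^3 .$$
Thus the invariant $1/108$ of [LLSZ] is given by Chiodo's class alone.

This can be checked against [LLSZ, §2.5]. In the first three propositions there, the terms involving $\mathcal D$ add up to $\frac29$, $-\frac{46}9$ and $\frac{44}9$, in units of $12^{-3}$. In the fourth they vanish. Their total is zero, as predicted.

## Appendix A. A residue computation

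Let $h$ be a polynomial of degree $D$, and let $\eta=(\eta_1,\dots,\eta_k)$. Define $\varphi$ and $z_l(\eta)$ by (2.4) and (2.5). Define $c_j$ by the expansion $\varphi(u)=\sum_jc_ju^{D-j}$ at infinity. Write $F_m(\eta)$ for the resulting value of $Q_{(D^m)}$, and put $w=t^kh(0)$.

The identities below are identities of rational functions. So we may take $h$ to have complex coefficients, and the $\eta_i$ to be distinct nonzero complex numbers.

**Lemma A.1.** *We have*
$$F_m(\eta)=\sum_{l=0}^m\binom ml_t\,(t)_l\,\big(t^{k-l}h(0)\big)^{m-l}\,z_l(\eta).\tag{A.1}$$

*Proof.* The constant term of $u^j\varphi(u)$ is $c_{D+j}$. So the operator $R_{ij}$ in (1.2) corresponds to multiplication by $u_i/u_j$, and
$$F_m(\eta)=\oint\cdots\oint\ \prod_{i<j}\frac{u_j-u_i}{u_j-tu_i}\ \prod_{i=1}^m\varphi(u_i)\,\frac{du_i}{2\pi\sqrt{-1}\,u_i}.$$
The contours are circles with $|u_1|>\max_i|\eta_i|$ and $|u_{i+1}|>q|u_i|$.

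Integrate first in $u_1$. The poles inside its contour are at $0$ and at the $\eta_i$, and they are simple. Multiplying $\varphi(u)$ by $(u-\eta_i)/(u-t\eta_i)$ deletes $\eta_i$ from (2.4). Therefore
$$F_m(\eta)=t^kh(0)\,F_{m-1}(\eta)+(1-t)\sum_{i=1}^k e_i\,F_{m-1}(\eta\setminus\eta_i),\tag{A.2}$$
where
$$e_i=h(\eta_i)\prod_{j\ne i}\frac{\eta_i-t\eta_j}{\eta_i-\eta_j}.$$

For a set $I$ with $l$ elements, apply the residue theorem to $u^{-1}\prod_{j\in I}\frac{u-t\eta_j}{u-\eta_j}$. This gives
$$(1-t)\sum_{i\in I}\ \prod_{j\in I\setminus\{i\}}\frac{\eta_i-t\eta_j}{\eta_i-\eta_j}=1-t^l .$$
Comparing the terms indexed by each $I$ in (2.5), we get
$$(1-t)\sum_{i=1}^ke_i\,z_{l-1}(\eta\setminus\eta_i)=(1-t^l)\,z_l(\eta).\tag{A.3}$$

We now use induction on $m$, starting from $F_0=1$. Substitute (A.1) for $m-1$ into (A.2) and apply (A.3). The coefficient of $h(0)^{m-l}z_l(\eta)$ is
$$(t)_l\;t^{(k-l)(m-l)}\left(t^l\binom{m-1}l_t+\binom{m-1}{l-1}_t\right)=(t)_l\;t^{(k-l)(m-l)}\binom ml_t .$$
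This proves (A.1). ∎

**Lemma A.2.** *We have*
$$\sum_{i=0}^m(-1)^i\,t^{\binom i2}\binom mi_t\,F_i(\eta)\,w^{m-i}=(-1)^m\,t^{\binom m2}(t)_m\,z_m(\eta).$$

*Proof.* Put $s=1/t$. Since $\binom ml_s=t^{-l(m-l)}\binom ml_t$, formula (A.1) becomes
$$F_m=\sum_l\binom ml_s\,w^{m-l}\,(t)_l\,z_l .$$
Gauss's inversion formula gives
$$(t)_m\,z_m=\sum_j(-1)^j\,s^{\binom j2}\binom mj_s\,w^j\,F_{m-j}.$$
Multiply by $(-1)^mt^{\binom m2}$ and set $i=m-j$. The result follows from $\binom m2-\binom j2-ij=\binom i2$. ∎
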